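\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\Net}{\mathcal N}
\newcommand{\dist}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Dynamical optimal transport in almost-linear time]{Dynamical optimal transport on Riemannian manifolds in almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

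\begin{abstract}
We prove that optimal transport on a compact Riemannian manifold with convex, possibly empty, boundary can be solved in almost-linear time, in every dimension. Given $p>1$, two measures on a quasi-uniform mesh with $n$ vertices, and access to the distance $d_g$, a deterministic algorithm returns a transport plan for the cost $d_g^p$ and Kantorovich potentials with duality gap at most $\eps$ in time $n^{1+o(1)}\log^{O(1)}(1/\eps)$. On closed manifolds, the same holds for the action of any Tonelli Lagrangian. For problems with $N$ time steps, a convex running cost and a convex final penalization, which include JKO steps and variational mean field games, $n$ is replaced by $Nn$.

The algorithm solves a logarithmic number of sparse flow problems, in which the mass passes through approximate midpoints at all scales. We also show that on a Cartesian grid one fixed flow problem, with $n\,2^{O(\sqrt{\log n})}$ unknowns, gives the quadratic Wasserstein distance between any two histograms exactly.
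\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the time needed to solve variational problems such as
\begin{equation}\label{eq_problem}
\min_{\rho,\mathbf v}\left\{\int_0^1\!\!\int_X\frac12|\mathbf v_t|^2\dd\rho_t\dd t+\int_0^1F(\rho_t)\dd t+G(\rho_1)\ :\ \partial_t\rho+\nabla\cdot(\rho\mathbf v)=0\right\}.
\end{equation}
Here $X$ is a compact Riemannian manifold of dimension $d$, the probability measure $\rho_t$ is carried by the velocity field $\mathbf v_t$, and $\rho_0$ is given. If $F=0$ and $G$ prescribes $\rho_1$, this is the formula of Benamou and Brenier \cite{BB} for $\frac12W_2^2(\rho_0,\rho_1)$. A convex $G$ gives one step of the JKO scheme \cite{JKO}, and a convex $F$ gives a variational mean field game \cite{BCS}. The kinetic energy may also be replaced by another Lagrangian.

Suppose that $X$ is meshed with $n$ vertices at spacing $\sigma\approx n^{-1/d}$. There are two classical ways to proceed. The first is to discretize the continuity equation. The resulting problem is sparse and, as Lavenant proved \cite{Lav}, when $F=0$ it converges for arbitrary data on manifolds with convex boundary. However, it carries an error of its own, and it has $n^{1+1/d}$ unknowns when the time step is of order $\sigma$. The second is to solve Kantorovich's linear program between measures on the vertices. This adds no error to that of sampling the data, but there are $n^2$ unknowns.

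We show that the second problem can be solved to high accuracy in time $n^{1+o(1)}$, which is less than the time needed to write down the first. This holds in the geometric setting of \cite{Lav}. It also holds for the three extensions discussed at the end of that article: final penalizations, running costs and other Lagrangians.

\subsection{Related work}

Discretizations of \eqref{eq_problem} were proposed on grids \cite{BB,PPO} and on triangulated surfaces \cite{LCCS}, among other settings. After the qualitative result of \cite{Lav}, rates were proved by Natale and Todeschi for smooth solutions \cite{NT}, and by Ishida and Lavenant for arbitrary measures on the torus, with a different scheme \cite{IL}. These results concern the discretization error and not the cost of solving the discrete problem.

Minimum-cost flows can be computed in time almost linear in the number of arcs \cite{CKLPPS,BCKLPPSS}. This solves Kantorovich's problem in time $n^{2+o(1)}$, the best bound that we know of at high accuracy on a general manifold. Better bounds have been published for flat geometries. On a Cartesian grid the quadratic cost splits over the coordinates, which gives an exact formulation with $dn^{1+1/d}$ unknowns \cite{ABGV} and a running time $n^{1+1/d+o(1)}$ \cite{JP}. In the plane, unit masses can be matched in time about $n^{3/2}$ \cite{SA}. Approximation schemes are faster in $n$ \cite{FL,LR}, but depend polynomially on the inverse of the error.

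Multiscale methods \cite{Mer,OR,Sch} select a sparse set of pairs from a coarse or a previous solution. They perform very well in practice. Schmitzer's method \cite{Sch}, which treats several non-quadratic and spherical costs and certifies optimality, is the closest to ours in spirit. To our knowledge, no almost-linear bound has been proved for these methods.

\subsection{Contribution and organization of this article}

Take any feasible Kantorovich potentials $u,v$, and let $s(x,y)=c(x,y)-u(x)-v(y)\geq0$ be their slack. We build a network with $O(n\log n)$ arcs whose shortest paths have a cost between $c$ and $c+s$. Thus the network is accurate on the pairs that the potentials favor, and increasingly rough on the others. A pair with slack $\delta^2$ is routed through a point within $O(\delta)$ of its midpoint. Since almost optimal trajectories cannot cross at a large angle, such a point serves only two balls of radius $O(\delta)$, and this keeps the network small. Solving the flow problem on the network and averaging its potentials with $u,v$ halves the duality gap.

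Section \ref{section_framework} isolates the one property of the cost that is needed and states the results. Section \ref{section_proof} proves the bound on the running time. Section \ref{section_examples} checks the property for powers of the Riemannian distance and for Tonelli Lagrangians. Section \ref{section_extension} returns to the continuous problem, and constructs the exact formulation on grids, which does not depend on the data.

We do not cover $p=1$, non-convex boundaries or strongly graded meshes. The factor $n^{o(1)}$ comes only from the flow algorithm of \cite{BCKLPPSS}, and we make no claim about practical speed.

\begin{rmk}
Several ingredients are borrowed. The geometric one is a form of Mather's shortening lemma \cite{Mat}, \cite[Chapter 8]{Vil}. That pairs of small slack lie near a $d$-dimensional set was used for entropic transport in \cite{CPT}. Passing dense geometric graphs to a flow solver through intermediate nodes is done in \cite{CCCK}. Turning rough approximations of reduced costs into accurate solutions is a known principle for shortest paths and transshipment \cite{KS,She,Zuz}. The recursion of Subsection \ref{subsection_grid} was suggested by the lower bounds for parametric shortest paths \cite{Car,MS}.
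\end{rmk}

\section{Framework and statement of the result}\label{section_framework}

\subsection{Space and costs}

A \emph{$d$-dimensional domain} is a compact metric space $(X,\dist)$ together with finitely many Lipschitz maps $\psi_i:[0,1]^d\to X$ whose images cover $X$. A compact connected Riemannian manifold, with or without boundary, is such a domain for its distance $d_g$. The letter $C$ and the notation $O(\cdot)$ stand for constants which may depend on the domain and on the number $\Lambda$ below.

\begin{defi}
Let $\V\subset X$ have $n\geq2$ points, and set $\sigma=n^{-1/d}$. For $1\leq\kappa\leq n$, we say that $\V$ is \emph{$\kappa$-uniform} if every closed ball of radius $\delta\geq\sigma$ contains at most $\kappa n\delta^d$ points of $\V$.
\end{defi}

The vertices of a quasi-uniform mesh of a manifold are $O(1)$-uniform. Independent samples from a bounded density are $O(\log n)$-uniform with high probability. Different supports at different times are handled by taking their union.

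The next definition says that a path can be cut in two halves, and that an approximate midpoint and one endpoint determine the other endpoint approximately.

\begin{defi}\label{def_stable}
Let $\Lambda\geq1$. A cost $c:X\times X\to\R$ has \emph{$\Lambda$-stable midpoints} if it comes with functions $c^-,c^+:X\times X\to\R$ such that the excess
\[
E(x,z,y):=c^-(x,z)+c^+(z,y)-c(x,y)
\]
has the following properties.
\begin{enumerate}[label=\textnormal{(A\arabic*)}]
\item\label{A1} $E\geq0$.
\item\label{A2} For all $x,y\in X$ there is $m\in X$ such that, for all $\delta>0$, all $z,z'$ at distance at most $\delta$ from $m$, and all $x',y'\in X$,
\begin{align*}
E(x',z,y)<E(x,z,y)+E(x,z',y)\quad&\Longrightarrow\quad\dist(x,x')\leq\Lambda\delta,\\
E(x,z,y')<E(x,z,y)+E(x,z',y)\quad&\Longrightarrow\quad\dist(y,y')\leq\Lambda\delta.
\end{align*}
\end{enumerate}
\end{defi}

For instance, take $c(x,y)=|x-y|^2$ on a convex subset of $\R^d$, and $c^\pm=2c$. Then $E(x,z,y)=4|z-\frac{x+y}2|^2$, and \ref{A2} holds with $m=\frac{x+y}2$ and $\Lambda=5$. Multiplying $c$ and $c^\pm$ by a positive number does not change $\Lambda$.

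\subsection{Discretization}

We are given $N\geq1$ time steps, a probability vector $P_0$ on $\V$ and costs $c_1,\dots,c_N$. For $1\leq k\leq N$ and $x\in\V$ we are also given a convex function $f_{k,x}$ on a closed interval $I_{k,x}\subset[0,1]$.

A family $\pi=(\pi_1,\dots,\pi_N)$ of nonnegative matrices on $\V\times\V$ is \emph{admissible} if there are vectors $P_1,\dots,P_N$, with $P_k(x)\in I_{k,x}$, such that $\pi_k$ has marginals $P_{k-1}$ and $P_k$. We assume that such a family exists, and we minimize
\begin{equation}\label{eq_J}
\J(\pi):=\sum_{k=1}^N\langle c_k,\pi_k\rangle+\sum_{k=1}^N\sum_{x\in\V}f_{k,x}(P_k(x)).
\end{equation}
Kantorovich's problem is the case where $N=1$ and each $I_{1,x}$ is a single point. With $\tau=1/N$ and $c_k=d_g^2/(2\tau)$, the functional \eqref{eq_J} is a discretization of \eqref{eq_problem} for local energies $F$ and $G$.

Potentials $\phi=(u_k,v_k)_{1\leq k\leq N}$ are \emph{feasible} if
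\[
s_k(x,y):=c_k(x,y)-u_k(x)-v_k(y)\geq0\qquad\text{for all }k\text{ and all }x,y\in\V.
\]
With $u_{N+1}=0$ and $w_k=v_k+u_{k+1}$, we set
\[
\mu_{k,x}:=\min_{r\in I_{k,x}}\big(f_{k,x}(r)+w_k(x)r\big),\qquad g_{k,x}(r):=f_{k,x}(r)+w_k(x)r-\mu_{k,x}\geq0,
\]
and the dual value is $\D(\phi):=\langle u_1,P_0\rangle+\sum_{k,x}\mu_{k,x}$. Substituting these definitions shows that, for every admissible $\pi$,
\begin{equation}\label{eq_gap}
\J(\pi)=\D(\phi)+\sum_k\langle s_k,\pi_k\rangle+\sum_{k,x}g_{k,x}(P_k(x)).
\end{equation}
In particular $\D(\phi)\leq\min\J$ if $\phi$ is feasible.

\begin{defi}
A \emph{network} $\Net$ on $\V$ is a finite acyclic directed graph with a real cost $\gamma_a$ on each arc $a$. Its nodes include two disjoint copies of $\V$: the entries, which have no incoming arc, and the exits, which have no outgoing arc. We denote by $c_\Net(x,y)$ the least cost of a path from the entry $x$ to the exit $y$.
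\end{defi}

For a function $M\geq0$ on the arcs, we write $\Div M=P-P'$ if outflow minus inflow equals $P$ at the entries, $-P'$ at the exits and $0$ elsewhere. This is a discrete continuity equation. Any such $M$ is a superposition of paths from entries to exits, so that
\begin{equation}\label{eq_BB}
\min\Big\{\sum_a\gamma_aM_a\ :\ M\geq0,\ \Div M=P-P'\Big\}=\min\big\{\langle c_\Net,\pi\rangle\ :\ \pi\text{ couples }P\text{ and }P'\big\}.
\end{equation}

It remains to say how the data are given. We say that they have \emph{size} $L$, an integer, if:
\begin{itemize}
\item $Nn\leq2^L$, and the entries of $P_0$ and the endpoints of the $I_{k,x}$ are multiples of $2^{-L}$;
\item the functions $c_k$, $c_k^\pm$ and $f_{k,x}$ are bounded by $2^L$ in absolute value;
\item $|f_{k,x}(r)-f_{k,x}(r')|\leq2^L|r-r'|^{1/2}$, which allows the entropy.
\end{itemize}
An \emph{evaluation} returns, to $O(L)$ binary digits, one value of $f_{k,x}$ at a dyadic number, or one value of $\dist$, $c_k$ or $c_k^\pm$. The arguments of the latter are points of $\V$ or images of dyadic points under the $\psi_i$. An evaluation counts as one operation. Remark \ref{rmk_oracle} explains how to implement it from the metric on a closed manifold.

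\subsection{Statement of the results}

\begin{theo}\label{theo_main}
Fix a $d$-dimensional domain and $\Lambda\geq1$. Let $\V$ be $\kappa$-uniform, let $c_1,\dots,c_N$ have $\Lambda$-stable midpoints, and let the data have size $L$. A deterministic algorithm computes an admissible $\pi$ and feasible potentials $\phi$ such that
\[
\J(\pi)-\D(\phi)\leq2^{-L}
\]
in time $(Nn)^{1+o(1)}(\kappa L)^{O(1)}$. It makes $Nn(\kappa L)^{O(1)}$ evaluations, and each $\pi_k$ has $O(\kappa^2n\log n)$ nonzero entries.
\end{theo}

\begin{theo}\label{theo_costs}
The following costs have $\Lambda$-stable midpoints for some $\Lambda$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The cost $\alpha\,d_g^p$, for $p>1$ and $\alpha>0$, on a smooth compact connected Riemannian manifold with convex, possibly empty, boundary. Here $\Lambda$ does not depend on $\alpha$.
\item The minimal action in a fixed time of a smooth Tonelli Lagrangian on a closed connected manifold.
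\end{enumerate}
\end{theo}

In particular, the $p$-Wasserstein distance between two measures on a quasi-uniform mesh is computed within $n^{-A}$, for any fixed $A$, in time $n^{1+o(1)}$. Since $\Lambda$ does not depend on $\alpha$, the bound for the costs $d_g^p/\tau^{p-1}$ holds whatever the ratio between $\tau$ and $\sigma$. No regularity or positivity is required of the measures, and the cut locus plays no role.

Theorem \ref{theo_main} rests on the following sparsification result.

\begin{theo}\label{theo_network}
Let $\V$ be $\kappa$-uniform and let $c$ have $\Lambda$-stable midpoints. Let $\eps>0$, and let $u,v:\V\to\R$ be such that $s(x,y):=c(x,y)-u(x)-v(y)\geq0$ on $\V\times\V$. With $O(\kappa^2n\log n)$ arithmetic operations and evaluations, one can build a network $\Net$ with $O(\kappa^2n\log n)$ arcs such that
\begin{equation}\label{eq_network}
c\leq c_\Net\leq c+s+\eps\qquad\text{on }\V\times\V.
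\end{equation}
Its paths have at most two arcs. Its arc costs are multiples of $\eps/8$, each within $\eps$ of a value of $c$, $c^-$ or $c^+$.
\end{theo}

This network depends on the potentials. Our last result is that, for the quadratic cost on a grid, a single network is exact for all data. It can therefore replace the transport cost in any optimization problem, for instance a barycenter problem.

\begin{theo}\label{theo_grid}
Let $\V=\{0,\dots,q-1\}^d$ and $n=q^d$. There is an explicit network with $n\,2^{O(\sqrt{\log n})}$ arcs such that $c_\Net(x,y)=|x-y|^2$ for all $x,y\in\V$. Hence, for all probability vectors $P,P'$ on $\V$,
\[
W_2^2(P,P')=\min\Big\{\sum_a\gamma_aM_a\ :\ M\geq0,\ \Div M=P-P'\Big\}.
\]
\end{theo}

\section{Proof of the complexity result}\label{section_proof}

\subsection{Proof of Theorem \ref{theo_network}}

We write $\hat c$ and $\hat c^\pm$ for evaluations of $c$ and $c^\pm$ rounded upwards to multiples of $\eps/8$, in such a way that $c\leq\hat c\leq c+\eps/4$, and likewise for $c^\pm$.

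\medskip

\emph{First step: construction.} Let $J$ be the least integer such that $2^{-J}\leq\sigma$. For each map $\psi_i$, consider the tree of the closed dyadic subcubes $Q$ of $[0,1]^d$ of generations $0,\dots,J$. Let $z_Q$ be the image under $\psi_i$ of the center of $Q$. Fix $\ell\geq1$ larger than $\sqrt d$ times the Lipschitz constants of the $\psi_i$, and set $\delta_j=\ell2^{-j}$. If $Q$ has generation $j$, then all of $\psi_i(Q)$ lies within $\delta_j$ of $z_Q$.

We attach two nonempty sets $A_Q,B_Q\subset\V$ to each cube. At the roots, $A_Q=B_Q=\V$. If $Q$ has generation $j\geq1$ and parent $Q'$, choose
\[
x_Q\in\operatorname*{argmin}_{x\in A_{Q'}}\big(\hat c^-(x,z_Q)-u(x)\big),\qquad y_Q\in\operatorname*{argmin}_{y\in B_{Q'}}\big(\hat c^+(z_Q,y)-v(y)\big).
\]
Let $A_Q$ be a subset of $A_{Q'}$ which contains all the points of $A_{Q'}$ within $\Lambda\delta_{j-1}$ of $x_Q$, and none farther than $3\Lambda\delta_{j-1}$. Approximate distances suffice to select it. Define $B_Q\subset B_{Q'}$ in the same way from $y_Q$.

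The network has one intermediate node for each cube $Q$. This node receives an arc of cost $\hat c^-(x,z_Q)$ from each entry $x\in A_Q$, and sends an arc of cost $\hat c^+(z_Q,y)$ to each exit $y\in B_Q$. In addition, if $Q$ has generation $J$, each pair $(x,y)\in A_Q\times B_Q$ is joined by a direct arc of cost $\hat c(x,y)$.

\medskip

\emph{Second step: size.} There are $O(2^{jd})$ cubes of generation $j$. For $1\leq j\leq J$ we have $\delta_{j-1}\geq\sigma$, so uniformity gives
\[
|A_Q|+|B_Q|\leq C\kappa n2^{-jd}.
\]
This also holds at the roots. Hence each of the $O(\log n)$ generations contributes $O(\kappa n)$ arcs. In generation $J$ there are $O(n)$ cubes, and the sets have $O(\kappa)$ points, so there are $O(\kappa^2n)$ direct arcs. The construction scans each set once for each of the $2^d$ children of its cube. The work is therefore proportional to the bound on the number of arcs.

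\medskip

\emph{Third step: accuracy.} By \ref{A1}, every path from $x$ to $y$ costs at least $c(x,y)$. For the upper bound, fix $x,y\in\V$ and let $m$ be given by \ref{A2}. In one of the trees there is a branch $Q_0\supset\dots\supset Q_J$ of cubes whose images contain $m$. If $(x,y)\in A_{Q_J}\times B_{Q_J}$, the direct arc proves \eqref{eq_network}.

Otherwise, let $j\geq1$ be the first index such that $(x,y)\notin A_{Q_j}\times B_{Q_j}$. We assume that $x\notin A_{Q_j}$, the other case being symmetric. Set $z=z_{Q_j}$, $z'=z_{Q_{j-1}}$ and $x'=x_{Q_j}$. Both $z$ and $z'$ are within $\delta_{j-1}$ of $m$. Since $x$ belongs to $A_{Q_{j-1}}$ and was discarded, $\dist(x,x')>\Lambda\delta_{j-1}$. By \ref{A2},
\begin{equation}\label{eq_far}
E(x',z,y)\geq E(x,z,y)+E(x,z',y).
\end{equation}
On the other hand, $x$ was a competitor in the choice of $x'$, so
\[
c^-(x',z)-u(x')\leq c^-(x,z)-u(x)+\eps/4.
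\]
Adding $c^+(z,y)-v(y)$ to both sides gives
\[
s(x',y)+E(x',z,y)\leq s(x,y)+E(x,z,y)+\eps/4.
\]
As $s(x',y)\geq0$, comparison with \eqref{eq_far} yields $E(x,z',y)\leq s(x,y)+\eps/4$. The node $Q_{j-1}$ is joined to both $x$ and $y$, and the path through it costs at most
\[
c(x,y)+E(x,z',y)+\eps/2\leq c(x,y)+s(x,y)+\eps.
\]
This proves \eqref{eq_network}. \qed

\subsection{Proof of Theorem \ref{theo_main}}

We use the following result, which is the deterministic version of the algorithm of \cite{CKLPPS}.

\begin{theo}[{\cite[Theorem 1.1]{BCKLPPSS}}]\label{theo_flow}
Consider a directed graph with $m$ arcs, integer demands and capacities bounded by $U$, and integer costs bounded by $K$, all in absolute value. A deterministic algorithm computes an exact minimum-cost flow in time $m^{1+o(1)}\log U\log K$.
\end{theo}

We also need optimal \emph{prices}. These are numbers $\lambda$ on the nodes such that $\gamma_a+\lambda(\mathrm{tail})-\lambda(\mathrm{head})$ is nonnegative on unsaturated arcs and nonpositive on arcs which carry flow. A second call provides them, as follows.

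The residual graph of an optimal flow has no negative cycle. Add a root joined to every node at cost zero. The distances $\lambda$ from the root are then optimal prices, bounded by $K$ times the number of nodes. To compute them, send one unit from the root to every node at minimum cost, with all capacities equal to the number of nodes. The cost of any such flow is $\sum\lambda$ plus its total reduced cost, which is nonnegative and vanishes for a shortest-path tree. An optimal flow therefore uses only arcs of zero reduced cost. Every node can be reached from the root along such arcs, and a graph search reads off $\lambda$.

\medskip

\emph{First step: rounding the penalizations.} Let $\eps$ be the largest power of two not exceeding $2^{-L}/(16Nn)$, and let $U=2^{2L}/\eps^2$. Both $1/\eps$ and $U$ are $2^{O(L)}$. We call \emph{grid points} the multiples of $1/U$.

We replace each $f=f_{k,x}$ by the piecewise affine function whose value at a grid point $r\in I_{k,x}$ is an evaluation of $f(r)+\eps r^2$ with error at most $\eps/(2U^2)$. These values are computed only when needed. Their second differences are at least $2\eps/U^2-4\eps/(2U^2)=0$, so the new function is convex. By the H\"older bound it is within $3\eps$ of $f$. Hence $\J$ and $\D$ change by at most $3Nn\eps$ each. It is enough to reach a gap of $10Nn\eps$ for the new functions, which we still denote by $f_{k,x}$.

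\medskip

\emph{Second step: a sparse problem.} Let $\phi$ be feasible potentials whose entries are dyadic numbers with $O(L)$ digits. We construct costs $\tilde c_k$ and convex functions $\tilde f_{k,x}$ on $I_{k,x}$ such that
\begin{equation}\label{eq_surrogate}
c_k\leq\tilde c_k\leq c_k+s_k+\eps,\qquad f_{k,x}\leq\tilde f_{k,x}\leq f_{k,x}+g_{k,x}+\eps.
\end{equation}
For $\tilde c_k$ we take $c_{\Net_k}$, where $\Net_k$ is given by Theorem \ref{theo_network} applied to $c_k,u_k,v_k$.

For $\tilde f_{k,x}$, we drop the indices. The function $g$ is convex, with values in $[0,2^{O(L)}]$ and minimum $0$. For $i=0,1,\dots,O(L)$, the grid points where $g\leq2^i\eps/2$ form an interval, and the last of these intervals contains all the grid points of $I$. We locate the minimum of $g$, and then these intervals, by bisection. Take as nodes their endpoints, together with the adjacent grid points in $I$.

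Between two consecutive nodes, one of three things happens: the nodes are adjacent grid points, or $g\leq\eps/2$ throughout, or $g$ stays between two consecutive thresholds. In each case the chord of $g$ lies between $g$ and $2g+\eps/2$. Since $f-g$ is affine, the interpolant of $f$ at the nodes lies between $f$ and $f+g+\eps/2$. We obtain $\tilde f$ by keeping its value at the left endpoint of $I$ and rounding its slopes upwards to multiples of $\eps/2$. Then $\tilde f$ is convex, has $O(L)$ pieces, and satisfies \eqref{eq_surrogate}.

We denote by $\tilde\J$, $\tilde\D$, $\tilde\mu_{k,x}$ the quantities associated with these new data.

\medskip

\emph{Third step: solving the sparse problem.} Place the networks $\Net_1,\dots,\Net_N$ one after the other, with capacity $2$ on all their arcs. Put the supply $P_0$ at the entries of $\Net_1$, and add a sink with demand $1$. Link the exit $x$ of $\Net_k$ to the entry $x$ of $\Net_{k+1}$, or to the sink if $k=N$, in the following way. The amount $\min I_{k,x}$ is transferred by adjusting the demands at the two ends. Each affine piece of $\tilde f_{k,x}$ gives one arc, whose capacity is the length of the piece and whose cost is its slope.

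The demands and capacities are multiples of $1/U$, and the costs are multiples of $\eps/8$ bounded by $2^{O(L)}$. The problem is feasible because each $\Net_k$ connects all pairs. After scaling, Theorem \ref{theo_flow} gives an optimal flow and optimal prices $\lambda$, which we normalize to vanish at the sink.

Each network carries a total flow $1$, so none of its arcs is saturated. At every intermediate node, pair the incoming flow greedily with the outgoing flow. Together with the direct arcs, this gives an admissible $\tilde\pi$, in which $\tilde\pi_k$ has no more nonzero entries than $\Net_k$ has arcs. Let $\tilde P_k$ be its marginals, and set
\[
\tilde u_k(x)=-\lambda(\text{entry }x\text{ of }\Net_k),\qquad\tilde v_k(y)=\lambda(\text{exit }y\text{ of }\Net_k).
\]
Summing the inequalities for the prices along paths shows that $\tilde u_k(x)+\tilde v_k(y)\leq\tilde c_k(x,y)$, with equality whenever $\tilde\pi_k(x,y)>0$. On a link, the pieces of slope less than $-\tilde w_k(x)$ are full and those of larger slope are empty. So $\tilde P_k(x)$ minimizes $\tilde f_{k,x}(r)+\tilde w_k(x)r$. By \eqref{eq_gap} for the new data,
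\begin{equation}\label{eq_exact}
\tilde\D(\tilde\phi)=\tilde\J(\tilde\pi)=\min\tilde\J.
\end{equation}
The entries of $\tilde\phi$ are multiples of $\eps/8$, and are bounded by $2^{O(L)}$ independently of $\phi$.

\medskip

\emph{Fourth step: halving the gap.} Let $\pi^*$ minimize $\J$, and set $\Gamma=\J(\pi^*)-\D(\phi)$. By \eqref{eq_surrogate}, \eqref{eq_exact} and \eqref{eq_gap},
\begin{equation}\label{eq_primal}
\J(\pi^*)\leq\J(\tilde\pi)\leq\tilde\J(\tilde\pi)\leq\tilde\J(\pi^*)\leq\J(\pi^*)+\Gamma+2Nn\eps.
\end{equation}
We define the next potentials $\phi'$ by
\[
u_k'=\frac{u_k+\tilde u_k-\eps}2,\qquad v_k'=\frac{v_k+\tilde v_k}2.
\]
They are feasible, because
\[
2\big(u_k'(x)+v_k'(y)\big)\leq(c_k-s_k)(x,y)+\tilde c_k(x,y)-\eps\leq2c_k(x,y).
\]
To estimate their dual value, drop the indices $k,x$ and take $r\in I\subset[0,1]$. Using $2w'\geq w+\tilde w-\eps$, then $f(r)+wr=g(r)+\mu$, then \eqref{eq_surrogate}, we find
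\[
2\big(f(r)+w'r\big)\geq f(r)+g(r)+\mu+\tilde wr-\eps\geq\tilde f(r)+\tilde wr+\mu-2\eps\geq\tilde\mu+\mu-2\eps.
\]
Minimize over $r$, sum over $k$ and $x$, and add the term involving $P_0$. With \eqref{eq_exact} and \eqref{eq_primal} we get
\[
2\D(\phi')\geq\D(\phi)+\tilde\D(\tilde\phi)-3Nn\eps\geq\D(\phi)+\J(\pi^*)-3Nn\eps.
\]
Thus the new gap satisfies $\Gamma'\leq\Gamma/2+3Nn\eps/2$.

\medskip

\emph{Fifth step: conclusion.} We start from $u_k=-2^L$ and $v_k=0$, which are feasible with $\Gamma\leq2^{O(L)}$. After $O(L)$ iterations, $\Gamma\leq4Nn\eps$. One more solution of the sparse problem gives, by \eqref{eq_primal},
\[
\J(\tilde\pi)-\D(\phi)\leq2\Gamma+2Nn\eps\leq10Nn\eps,
\]
as required. The potentials stay bounded by $2^{O(L)}$ and gain at most one binary digit per iteration, so they always have $O(L)$ digits. Each iteration makes $Nn(\kappa L)^{O(1)}$ evaluations and arithmetic operations, and calls Theorem \ref{theo_flow} twice on a graph with $O(Nn\kappa^2L)$ arcs. This gives the announced running time. \qed

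\section{Costs with stable midpoints}\label{section_examples}

This section proves Theorem \ref{theo_costs}. It does not use Section \ref{section_proof}.

\subsection{Powers of the Riemannian distance}

Convexity of the boundary means that its second fundamental form is nonnegative. Then $X$ is a locally convex subset of a slightly larger manifold \cite{Bis}, and its shortest paths are Riemannian geodesics. After rescaling the metric, which does not change $\Lambda$, the space $X$ has curvature at least $-1$ locally in the sense of Alexandrov. The bound is then global by Toponogov's theorem \cite[Theorem 10.3.1]{BBI}.

We use it in the following form. Let $\xi,\eta\in T_zX$ be the initial velocities of minimizing geodesics, parametrized on $[0,1]$, from $z$ to $x$ and from $z$ to $y$. Let $a=|\xi|$, $b=|\eta|$, and let $\vartheta$ be the angle between $\xi$ and $\eta$. Then
\begin{equation}\label{eq_hinge}
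\cosh d_g(x,y)\leq\cosh a\cosh b-\sinh a\sinh b\cos\vartheta.
\end{equation}

We may assume $\alpha=1$. We take $c^\pm=2^{p-1}d_g^p$, so that
\[
E(x,z,y)=2^{p-1}(a^p+b^p)-d_g(x,y)^p.
\]
In this subsection, constants depend only on $p$ and on the diameter of the rescaled manifold. The size of the excess is described by the function
\[
\Phi(t,\delta):=(t+\delta)^{p-2}\delta^2,\qquad\Phi(0,0):=0.
\]
Considering the cases $p\geq2$ and $p<2$ separately, one sees that
\begin{equation}\label{eq_growth}
\Phi(t,\lambda\delta)\geq\lambda^{\min(p,2)}\Phi(t,\delta)\qquad\text{for }\lambda\geq1.
\end{equation}

\begin{lm}
With the notation above,
\begin{align}
d_g(x,y)&\leq C|\xi-\eta|,\label{eq_lip}\\
E(x,z,y)&\geq C^{-1}\Phi(|\eta|,|\xi+\eta|).\label{eq_lower}
\end{align}
Moreover, if $m$ is the midpoint of a minimizing geodesic from $x$ to $y$ and $d_g(z,m)\leq\delta$, then
\begin{equation}\label{eq_upper}
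E(x,z,y)\leq C\Phi\big(d_g(x,y)/2,\delta\big).
\end{equation}
\end{lm}

\begin{proof}
Write $D=d_g(x,y)$. By \eqref{eq_hinge},
\begin{align*}
D^2/2\leq\cosh D-1&\leq\cosh(a-b)-1+\sinh a\sinh b\,(1-\cos\vartheta)\\
&\leq C\big((a-b)^2+2ab(1-\cos\vartheta)\big)=C|\xi-\eta|^2,
\end{align*}
which is \eqref{eq_lip}.

For \eqref{eq_lower} we may assume $a+b>0$. By \eqref{eq_hinge} again, and since $D\leq a+b$,
\[
ab(1+\cos\vartheta)\leq\cosh(a+b)-\cosh D\leq C(a+b)(a+b-D).
\]
Therefore
\[
(a+b)^p-D^p\geq(a+b)^{p-1}(a+b-D)\geq C^{-1}(a+b)^{p-2}ab(1+\cos\vartheta).
\]
Since $p>1$, we have $\frac12\big((1+t)^p+(1-t)^p\big)-1\geq t^2/C$ on $[-1,1]$. With $t=(a-b)/(a+b)$ this reads
\[
2^{p-1}(a^p+b^p)-(a+b)^p\geq C^{-1}(a+b)^{p-2}(a-b)^2.
\]
Adding the last two estimates gives $E(x,z,y)\geq C^{-1}(a+b)^{p-2}|\xi+\eta|^2$. This is \eqref{eq_lower}, because $a+b$ and $|\eta|+|\xi+\eta|$ are within a factor $2$ of each other.

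For \eqref{eq_upper}, set $l=D/2$. Then $|a-l|\leq\delta$, $|b-l|\leq\delta$ and $E(x,z,y)=2^{p-1}(a^p+b^p-2l^p)$. If $\delta\geq l/2$, then $E(x,z,y)\leq C\delta^p\leq C\Phi(l,\delta)$. If $\delta<l/2$, apply \eqref{eq_hinge} at $m$ to the pairs $(x,z)$ and $(y,z)$. The two angles add up to $\pi$, so
\[
\cosh a+\cosh b\leq2\cosh l\cosh\delta.
\]
By convexity of $\cosh$,
\[
(a+b-2l)\sinh l\leq\cosh a+\cosh b-2\cosh l\leq C\delta^2,
\]
hence $a+b-2l\leq C\delta^2/l$. Taylor's formula on $[l/2,3l/2]$ then gives
\[
a^p+b^p-2l^p\leq pl^{p-1}(a+b-2l)+Cl^{p-2}\delta^2\leq C\Phi(l,\delta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_costs} \textnormal{(i)}]
Property \ref{A1} follows from \eqref{eq_lower}. For \ref{A2}, let $m$ be the midpoint of a minimizing geodesic from $x$ to $y$, and let $z,z'$ be within $\delta$ of $m$. By symmetry we only treat the first implication. Let $\xi,\xi',\eta$ be initial velocities of minimizing geodesics from $z$ to $x,x',y$, and set $b=|\eta|$.

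Since $|b-d_g(x,y)/2|\leq\delta$, the numbers $b+\delta$ and $d_g(x,y)/2+\delta$ are within a factor $2$ of each other. By \eqref{eq_upper}, both $E(x,z,y)$ and $E(x,z',y)$ are then at most $C\Phi(b,\delta)$. Under the hypothesis of the implication, so is $E(x',z,y)$, with a doubled constant. By \eqref{eq_lower},
\[
\Phi(b,|\xi+\eta|)\leq C\Phi(b,\delta),\qquad\Phi(b,|\xi'+\eta|)\leq C\Phi(b,\delta).
\]
By \eqref{eq_growth}, this forces $|\xi+\eta|\leq C\delta$ and $|\xi'+\eta|\leq C\delta$. Finally, \eqref{eq_lip} gives $d_g(x,x')\leq C|\xi-\xi'|\leq C\delta$.
\end{proof}

\begin{rmk}\label{rmk_oracle}
On a closed manifold and at polynomial accuracy, the distance need not be known in advance. Suppose that $X$ is a smooth submanifold of a Euclidean space. Suppose also that the relevant points, an orthonormal frame at each of them, and a smooth extension of the geodesic vector field can be computed to any number of digits in polynomial time. If $K$ is such that $d_g(x,y)\leq K|x-y|$ on $X$, then
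\[
d_g(x,y)=\min_\xi\big(|\xi|+K|\exp_x\xi-y|\big),
\]
where $\xi$ ranges over a large fixed cube of $T_xX$.

Fix an integer $k$ and cut this cube into subcubes of side about $\eps^{1/k}$. On each of them, replace $\exp_x$ by an interpolating polynomial of degree $k$, whose nodal values are computed by a Runge--Kutta method of order $k$ and step $\eps^{1/k}$. The error is $O(\eps)$. On each subcube there remains a semialgebraic function of bounded complexity, which is minimized within $\eps$ in time $\log^{O(1)}(1/\eps)$ by bisection and Tarski's decision procedure. One evaluation therefore costs $\eps^{-(d+1)/k}\log^{O(1)}(1/\eps)$. As $k$ is arbitrary, for $L=O(\log n)$ and $\kappa=O(1)$ the total time in Theorem \ref{theo_main} remains $O((Nn)^{1+\eta})$ for every $\eta>0$, when $p$ is rational.
\end{rmk}

\subsection{Tonelli Lagrangians}

Let $X$ be closed and connected, with an auxiliary Riemannian metric. Let $\mathcal L:TX\to\R$ be smooth, superlinear in the fibers, and with positive definite fiberwise Hessian. Let $h_t(x,y)$ be the least action of a curve joining $x$ to $y$ in time $t$. By a change of time scale it is enough to treat $c=h_1$, and we take $c^\pm=h_{1/2}$. Constants now depend on $\mathcal L$.

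We use two classical facts, see \cite{Mat} and \cite[Appendix B]{FF}. First, minimizers in time $1/2$ exist, are trajectories of the Hamiltonian flow, and have uniformly bounded momenta. Second, $h_{1/2}$ is semiconcave, with the momenta as supergradients. More precisely, let $\theta\in T_z^*X$ be the final momentum of a minimizer from $x$ to $z$, and $\zeta\in T_z^*X$ the initial momentum of a minimizer from $z$ to $y$. Then, for a constant $K$ and all $w\in T_zX$,
\begin{align*}
h_{1/2}(x,\exp_zw)&\leq h_{1/2}(x,z)+\theta(w)+K|w|^2,\\
h_{1/2}(\exp_zw,y)&\leq h_{1/2}(z,y)-\zeta(w)+K|w|^2.
\end{align*}

\begin{proof}[Proof of Theorem \ref{theo_costs} \textnormal{(ii)}]
Concatenation of curves gives \ref{A1}. Adding the two inequalities above, we find
\begin{equation}\label{eq_semiconcave}
0\leq E(x,\exp_zw,y)\leq E(x,z,y)+(\theta-\zeta)(w)+2K|w|^2.
\end{equation}
Minimizing the right-hand side over $w$ yields
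\begin{equation}\label{eq_momenta}
|\theta-\zeta|^2\leq8K\,E(x,z,y).
\end{equation}
Let $m$ be the position at time $1/2$ of a minimizer from $x$ to $y$. Then $E(x,m,y)=0$, so \eqref{eq_semiconcave} and \eqref{eq_momenta} at $m$ show that $E(x,z,y)\leq2K\delta^2$ whenever $d_g(z,m)\leq\delta$.

Under the hypothesis of the first implication of \ref{A2}, we thus have $E(x',z,y)\leq4K\delta^2$. Let $\theta'$ be the final momentum of a minimizer from $x'$ to $z$. By \eqref{eq_momenta}, $|\theta-\zeta|\leq4K\delta$ and $|\theta'-\zeta|\leq6K\delta$. The points $x$ and $x'$ are obtained by following the Hamiltonian flow backwards for a time $1/2$ from $(z,\theta)$ and $(z,\theta')$. This flow is Lipschitz on compact sets, so $d_g(x,x')\leq C|\theta-\theta'|\leq C\delta$. The second implication is proved in the same way with the forward flow.
\end{proof}

\section{Extensions}\label{section_extension}

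\subsection{Arbitrary measures and running costs}

Let $X$ be as in Theorem \ref{theo_costs} (i). Assume that it is partitioned into Borel cells $K_x\ni x$, for $x\in\V$, of diameter at most $C\sigma$ and volume $|K_x|\geq\sigma^d/C$. Then $\V$ is $O(1)$-uniform. We sample a probability measure $\rho$, and reconstruct a probability vector $P$, by
\[
S\rho=\sum_{x\in\V}\rho(K_x)\,\delta_x,\qquad RP=\sum_{x\in\V}\frac{P(x)}{|K_x|}\mathbf 1_{K_x}.
\]
Both operations move mass by at most $C\sigma$. Rounding the masses to $O(\log n)$ digits adds at most $C\sigma$ in the distance $W_p$. Hence Theorem \ref{theo_main}, with $N=1$, gives $W_p(\rho_0,\rho_1)$ within $O(\sigma)$ in time $\sigma^{-d-o(1)}$, for \emph{arbitrary} probability measures known through the masses of the cells.

With a running cost, the link with the continuous problem is a standard argument, which we include for completeness. Let $\beta:[0,\infty)\to[0,\infty)$ be convex, continuous and superlinear. Set $F(\rho)=\int_X\beta(\rho(x))\dd x$ if $\rho$ has a density, and $F(\rho)=+\infty$ otherwise. This functional is weakly lower semi-continuous. Writing $|\dot\rho_t|$ for the metric speed in $W_2$, we consider \eqref{eq_problem} with fixed endpoints $\rho_0,\rho_1$, in the form
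\begin{equation}\label{eq_continuous}
\min_\rho\int_0^1\Big(\frac12|\dot\rho_t|^2+F(\rho_t)\Big)\dd t.
\end{equation}
In \eqref{eq_J} we take $\tau=1/N$ and $c_k=d_g^2/(2\tau)$. For $k<N$ we take $f_{k,x}(r)=\tau|K_x|\beta(r/|K_x|)$ on $[0,1]$. We prescribe $P_0$ and $P_N$ within $C\sigma$ of $\rho_0$ and $\rho_1$ in $W_2$, with $f_{N,x}=0$. For $\beta(r)=r^\nu$ with $\nu>1$, or for $\beta(r)=r\log r-r+1$, these data can be taken of size $O(\log(Nn))$. The problem is then solved in time $(Nn)^{1+o(1)}$.

\begin{prop}
Assume that the value of \eqref{eq_continuous} is finite, and let $\tau\to0$ and $\sigma/\tau\to0$. Then $\min\J$ converges to this value. If $\J(\pi)-\min\J\to0$, the curves obtained by moving the atoms of the $\pi_k$ along minimizing geodesics converge uniformly, up to extraction, to a minimizer of \eqref{eq_continuous}.
\end{prop}

\begin{proof}
Let $\rho$ be a competitor of finite cost in \eqref{eq_continuous}. Set $t_0=0$, $t_N=1$ and $t_k=(k-1+\theta)\tau$ for $0<k<N$. By averaging, there is $\theta\in(0,1)$ such that $\tau\sum_{0<k<N}F(\rho_{t_k})\leq\int_0^1F(\rho_t)\dd t$. Take $P_k=S\rho_{t_k}$ for $0<k<N$. By Jensen's inequality, $F(RP_k)\leq F(\rho_{t_k})$. All the increments $t_k-t_{k-1}$ are at most $\tau$, except the last, which is at most $2\tau$. The Cauchy--Schwarz and Minkowski inequalities give
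\[
\Big(\sum_k\frac{W_2^2(P_{k-1},P_k)}\tau\Big)^{1/2}\leq\Big(\int_0^1|\dot\rho_t|^2\dd t+\int_{1-2\tau}^1|\dot\rho_t|^2\dd t\Big)^{1/2}+\frac{C\sigma}\tau.
\]
So $\limsup\min\J$ is at most the cost of $\rho$.

Conversely, suppose that $\J(\pi)$ stays bounded. The interpolated curves have kinetic energy at most $\sum_k\langle c_k,\pi_k\rangle$, so they are equicontinuous. A subsequence converges uniformly to a curve $\rho$ from $\rho_0$ to $\rho_1$. For $t\in((k-1)\tau,k\tau]$, the measure $RP_k$ is within $C(\sqrt\tau+\sigma)$ of the interpolated curve at time $t$, so it converges to $\rho_t$. Lower semi-continuity of the kinetic energy and of $F$, with Fatou's lemma, shows that the cost of $\rho$ is at most $\liminf\J(\pi)$. The two bounds prove both claims.
\end{proof}

Unlike the convergence results of \cite{Lav}, this proposition has a condition on the step sizes. The running time has none.

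\subsection{An exact formulation on Cartesian grids}\label{subsection_grid}

Routing the mass through midpoints taken on a coarse grid creates an error. For the quadratic cost, this error depends only on the residues of the two endpoints. A network which remembers these residues can subtract it.

\begin{proof}[Proof of Theorem \ref{theo_grid}]
We start with $d=1$. Write $[q]=\{0,\dots,q-1\}$, and let $T(q)$ be the least number of arcs of a network on $[q]$ with cost $(i-j)^2$. Then $T$ is nondecreasing and $T(1)=1$. A network can be made to represent $\alpha(i-j)^2+a(i)+a'(j)$, for $\alpha>0$, without adding arcs. It suffices to multiply all the costs by $\alpha$, and then to modify the arcs which leave the entries and those which reach the exits.

\medskip

\emph{First step: a recursion.} Let $b\geq2$ be an integer and let $i,j\in[bq]$. Write $i=bI+\xi$ and $j=bJ+\eta$, with $I,J\in[q]$ and $\xi,\eta\in[b]$. For every integer $m$,
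\[
\tfrac12(2i-bm)^2+\tfrac12(bm-2j)^2=(i-j)^2+(i+j-bm)^2.
\]
The minimum over $m$ of the last term is $\omega(\xi,\eta):=\operatorname{dist}(\xi+\eta,b\Z)^2$, and it is attained in $[3q]$. Hence
\begin{equation}\label{eq_identity}
(i-j)^2=\min_{m\in[3q]}\Big(\tfrac12(2i-bm)^2-\omega(\xi,\eta)+\tfrac12(bm-2j)^2\Big).
\end{equation}
We realize \eqref{eq_identity} with two intermediate layers, each a copy of $[3q]\times[b]$, and with the transitions
\[
i=bI+\xi\ \longrightarrow\ (m,\xi)\ \longrightarrow\ (m,\eta)\ \longrightarrow\ j=bJ+\eta.
\]
The middle transition consists of $3qb^2$ arcs, of costs $-\omega(\xi,\eta)$.

For the first transition, fix $\xi$ and one of the three blocks $m=lq+m'$, where $l\in\{0,1,2\}$ and $m'\in[q]$. The required cost $\frac12(2bI+2\xi-bm)^2$ is equal to $b^2(I-m')^2$, plus a function of $I$, plus a function of $m'$. It is therefore represented by a network with $T(q)$ arcs. The last transition is symmetric.

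Every path from $i$ to $j$ goes through $(m,\xi)$ and then $(m,\eta)$, for some $m$ and for the residues $\xi,\eta$ of $i,j$. By \eqref{eq_identity}, the network has cost $(i-j)^2$. Thus
\[
T(bq)\leq6b\,T(q)+3qb^2.
\]

\medskip

\emph{Second step: counting.} The numbers $t_k=T(b^k)/b^k$ satisfy $t_k+b\leq6(t_{k-1}+b)$, so $t_k\leq6^k(1+b)$. Given $q\geq2$, take $k=\lceil\sqrt{\log_2q}\,\rceil$ and $b=2^k$. Then $q\leq b^k\leq4^kq$, and
\[
T(q)\leq q\,24^k(1+2^k)=q\,2^{O(\sqrt{\log q})}.
\]
In dimension $d$ we change one coordinate at a time, as in \cite{ABGV}. Each of the $d$ stages uses one copy of the one-dimensional network for each of the $q^{d-1}$ lines in the corresponding direction. The total cost is $|x-y|^2$, and there are $dq^{d-1}T(q)$ arcs. The formula for $W_2^2$ follows from \eqref{eq_BB}.
\end{proof}

\begin{rmk}
The arithmetic of the grid is essential here. For a generic set of $n$ points, the $n(n-1)/2$ squared distances are linearly independent over $\mathbb Q$. In an exact network each of them is a sum of arc costs, so there are at least $n(n-1)/2$ arcs. On a general mesh, a single sparse network therefore cannot be exact for all data. We do not know whether the factor $2^{O(\sqrt{\log n})}$ in Theorem \ref{theo_grid} can be replaced by a power of $\log n$.
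\end{rmk}

\end{document}
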